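\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

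\begin{document}

\title[Graded characters and the unitary dual]{Graded characters and the unitary dual\\ of a complex reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge filtration turns an irreducible representation of a complex reductive group, with real infinitesimal character, into a graded module supported in the closure of a nilpotent orbit. We give closed formulas for the graded character of this module and for the graded trace of the Cartan involution on it. The first formula lives in the affine Hecke algebra and the second in its Lusztig--Vogan module of twisted involutions. This computes the signature of the invariant Hermitian form on every $K$-type. A Hermitian representation is unitary exactly when finitely many Lusztig--Vogan type polynomials at $-q$ agree, up to a common sign, with their Kazhdan--Lusztig counterparts at $q$. The $(-q)$-identity of Lusztig and Yun is the tempered case. For $GL(n)$ the graded characters include all ribbon tableau polynomials of Lascoux, Leclerc and Thibon.
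\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, regarded as a real Lie group, and let $L$ be an irreducible Harish-Chandra module for $G$ with real infinitesimal character. Schmid and Vilonen \cite{SV} observed that $L$ has a canonical Hodge filtration. The associated graded $\gr L$ is a finitely generated graded $G$-equivariant $\C[\fg]$-module, supported in the closure of one nilpotent orbit. Let $K_{\la,L}(q)$ be the Poincar\'e polynomial of the multiplicity space of the irreducible $G$-module $V_\la$ in $\gr L$.

Shimozono and Weyman \cite{SW} studied a family of modules of this kind for $GL(n)$, made from vector bundles on resolutions of the orbit closures. Their tableau, vanishing and monotonicity conjectures are now theorems \cite{BMP} \cite{Ka2}. They found the two-column Macdonald--Kostka coefficients among their graded characters, and they pointed to an unexplained relation with the ribbon tableau (LLT) polynomials of \cite{LLT}. Grojnowski and Haiman \cite{GH} later related the two families by a calculation in the affine Hecke algebra. This suggests looking for a larger family of modules on nilpotent orbit closures, defined in every type and governed by that algebra. The modules $\gr L$ form such a family.

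If $L$ is tempered, then $K_{\la,L}(q)$ is a Kostka--Foulkes polynomial, and hence an affine Kazhdan--Lusztig polynomial $P$ \cite{Ka1} \cite{Lu1}. Theorem \ref{mult thm} extends this to every $L$.

Our main result, Theorem \ref{sig thm}, concerns Hermitian $L$. It computes the graded trace of the Cartan involution on $\gr L$ in the module spanned by the twisted involutions of the affine Weyl group \cite{Lu2} \cite{LV}. The canonical basis of this module defines polynomials $P^\sigma$. Lusztig conjectured, and proved with Yun \cite{LY}, that $P^\sigma(-q)=P(q)$ in the case of Kostka--Foulkes polynomials. We attach a pair of polynomials $Q_\la,Q^\sigma_\la$ to every Hermitian $L$, and show that \emph{$L$ is unitary if and only if the same identity holds for these pairs}, up to one sign (Corollary \ref{unitary cor}). Only an explicit finite set of weights $\la$ has to be tested. The unitarity problem reduces to real infinitesimal character \cite[Ch.~XVI]{Kn}, so this describes the unitary dual of every complex reductive group in terms of affine Weyl groups. The description is a test for each representation. It does not produce a list of those that pass.

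As an application, we show that every LLT polynomial, for an arbitrary tuple of skew shapes, is the polynomial part of the graded character of some $\gr L$ for $GL(n)$ (Theorem \ref{llt thm}). It follows that all Macdonald--Kostka coefficients are graded multiplicities in modules supported in nilpotent orbit closures.

Signatures can already be computed by the recursive deformation algorithm of Adams, van Leeuwen, Trapa and Vogan \cite{ALTV}. Davis and Vilonen \cite{DV1} \cite{DV2} lifted that algorithm to Hodge filtrations and proved that the filtration detects unitarity. We rely on their theorems, and our proof solves this recursion for complex groups. The affine Hecke algebra was brought into the subject by Davis and Mason-Brown \cite{DM}, where it acts on filtered $\mathcal D$-modules. Yee \cite{Ye} expressed signatures of irreducible Verma modules through Hall--Littlewood polynomials at $q=-1$.

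\section{The polynomials $K_{\la,L}(q)$}

We first define the graded multiplicities and recall the three facts about them that come from Hodge theory. We then set up the affine Weyl group and state the formulas. They are proved in section \ref{proof sec}.

\subsection{The Hodge filtration}

After passing to a finite cover, we may assume that the derived group of $G$ is simply connected. Let $\Lambda$ be the weight lattice, $\Phi^+$ the positive roots, $\rho$ their half sum, $W$ the Weyl group, $w_0$ its longest element, and $N=\ell(w_0)$. Let $\BB=G/B$, with $B$ chosen so that dominant line bundles have sections. For real weights, $\kappa\le\kappa'$ means that $\kappa'-\kappa$ is a nonnegative real combination of positive roots. The letter $\ep$ denotes a sufficiently small positive number.

A Harish-Chandra module for $G$ is a module for the pair $(\fg\oplus\fg,G)$, with $G$ embedded diagonally. The $K$-types are the $V_\la$, and the Cartan involution $\theta$ exchanges the two summands.

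A \textit{parameter} is a triple $(\xi,\zeta,w)\in\Lambda_\R\times\Lambda_\R\times W$ with $\xi+w\zeta\in\Lambda$. It is \textit{dominant} if $\xi$ and $\zeta$ are. The $G$-orbit $O_w$ of $(B,wB)$ in $\BB\times\BB$ then carries a unique irreducible equivariant local system with twist $(\xi-\rho,\zeta-\rho)$. Let $\Delta_w$, $\nabla_w$ and $\LL_w$ be its $!$-extension, $*$-extension and intermediate extension. These are twisted mixed Hodge modules \cite{DV1}. We Tate twist them so that their Hodge filtrations begin in degree $0$.

Suppose the parameter is dominant. Then $\Gamma(\Delta_w)$ and $\Gamma(\nabla_w)$ have the composition factors of a principal series, and $L(\xi,\zeta,w)=\Gamma(\LL_w)$ is irreducible or zero. Every irreducible module with real infinitesimal character arises exactly once in this way. It is Hermitian if and only if $\xi=\zeta$ and $w^2=1$. In that case $\theta$ acts on $\Delta_w$, $\nabla_w$ and $\LL_w$, and we may change the sign of each action.

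For an equivariant Hodge module $\MM$ with dominant twist, filter $\Gamma(\MM)$ by the spaces $\Gamma(F_p\MM)$ and put
\begin{align*}
K_{\la,\MM}(q)&=\sum_p q^p\dim\Hom_G(V_\la,\gr_p\Gamma(\MM)),\\
K^\theta_{\la,\MM}(q)&=\sum_p(-q)^p\tr\bigl(\theta\mid\Hom_G(V_\la,\gr_p\Gamma(\MM))\bigr).
\end{align*}
The second is defined when $\theta$ acts on $\MM$. For $\MM=\LL_w$ we write $K_{\la,L}$ and $K^\theta_{\la,L}$. The following are Theorems 1.3, 1.1 and 1.9 of \cite{DV2}, specialized to our setting.
\begin{enumerate}
\item[(H1)] The sheaves $F_p\MM$ have no higher cohomology. Hence $K_{\la,\MM}$ and $K^\theta_{\la,\MM}$ are additive in $\MM$.
\item[(H2)] Let $\tau$ be $(-w\rho,\rho)$, or $(\rho,-w^{-1}\rho)$, or their sum. At the twists $(\xi,\zeta)\pm\ep\tau$ the three extensions coincide. Their associated graded is canonically isomorphic to $\gr\nabla_w$ for the sign $+$, and to $\gr\Delta_w$ for the sign $-$.
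\item[(H3)] If $L$ is Hermitian, the signature of its invariant form on $\Hom_G(V_\la,L)$ is $\pm K^\theta_{\la,L}(1)$, with a sign independent of $\la$.
\end{enumerate}
The hypothesis needed for (H2) is that a multiple of $\tau$ be the weight of a $G$-invariant equation for the boundary of $O_w$. Extremal Pl\"ucker coordinates supply these equations. If $w^2=1$ and $\tau$ is the sum, the equation can be taken $\theta$-invariant, so for $\xi=\zeta$ the isomorphisms respect $\theta$.

\begin{ex}\label{tempered ex}
Let $w=1$ and $\mu=\xi+\zeta$. The orbit is the diagonal, and $\gr\LL_1$ is the line bundle of weight $\mu$ on its conormal bundle $T^*\BB$. So $K_{\la,L}(q)$ is the Kostka--Foulkes polynomial $K_{\la,\mu}(q)$. If $\xi=\zeta$, then $\theta$ acts by $-1$ on the normal bundle, and $K^\theta_{\la,L}=\pm K_{\la,\mu}$.
\end{ex}

\subsection{Alcoves}

Let $\Wh=\Lambda\rtimes W$ act on $\Lambda_\R$. The \textit{walls} are the hyperplanes $\inner{\kappa}{\alpha^\vee}=k$ with $\alpha\in\Phi^+$ and $k\in\Z$. Such a wall is crossed \textit{upward} when $\inner{\kappa}{\alpha^\vee}$ increases. A point on no wall is \textit{generic}. Let $\mathcal A$ be the fundamental alcove, and say that $x\in\Wh$ \textit{lies at} $\kappa$ if $\kappa\in x\mathcal A$. The map $\delta=-w_0$ preserves $\mathcal A$. Put $x^*=\delta x\delta$. For dominant $\la$, let $n_\la=w_0t_\la$ be the longest element of $Wt_\la W$.

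Let $\HH(u)$ be the Hecke algebra of $\Wh$, with $(T_s+1)(T_s-u)=0$. Let $h\mapsto h^\top$ be its antiautomorphism $T_x\mapsto T_{x^{-1}}$, and put
\begin{equation*}
C_\la=\sum_zP_{z,n_\la}(u)\,T_z ,
\end{equation*}
where $P$ denotes a Kazhdan--Lusztig polynomial. Square brackets extract coefficients. By \cite{Ka1} \cite{Lu1},
\begin{equation}\label{LK}
K_{\la,\mu}(q)=q^{(\ell(n_\la)-\ell(n_\mu))/2}P_{n_\mu,n_\la}(q^{-1}).
\end{equation}

An expression $x=s_1\dotsm s_l\omega$ with $\ell(\omega)=0$ gives a gallery from $\mathcal A$ to $x\mathcal A$. Let $e_i=1$ if its $i$-th step is upward and $e_i=-1$ otherwise. Then
\begin{equation*}
e(x)=e_1+\dots+e_l\qquad\text{and}\qquad\Theta_x=T_{s_1}^{e_1}\dotsm T_{s_l}^{e_l}T_\omega
\end{equation*}
depend only on $x$ \cite{Go}. If $x\mathcal A$ is in the dominant chamber, they are $\ell(x)$ and $T_x$.

\subsection{The multiplicity formula}\label{mult sub}

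Fix a dominant parameter $(\xi,\zeta,w)$. Let $\Phi^+_\xi$ be the set of $\alpha\in\Phi^+$ with $\inner{\xi}{\alpha^\vee}\in\Z$, and let $W_\xi$ be the Coxeter group generated by their reflections. Call $W_\xi w$ the \textit{block}. It has a unique element $w_\circ$ with $w_\circ^{-1}\Phi_\xi^+\subset\Phi^+$. We use the bijection $g\mapsto gw_\circ$ to carry the length function $\ell_\xi$ and the polynomials $P_{y,w}$ from $W_\xi$ to the block.

Choose $x$ at $\xi-\ep\rho$ and $x'$ at $\zeta-\ep\rho$. For $y$ in the block, put
\begin{equation*}
\iota_y(\kappa)=\xi+y\zeta-y\kappa,\qquad z_y=x^{-1}\iota_y\,x'\delta\in\Wh .
\end{equation*}
Define
\begin{align*}
Q_\la(u)&=\sum_y(-1)^{\ell_\xi(w)-\ell_\xi(y)}P_{y,w}(u)\;[T_{z_y}]\bigl(\Theta_x^\top\,C_\la\,\Theta_{x'^*}\bigr),\\
E_\la&=\tfrac12\bigl(e(x)+e(x')+\ell(n_\la)+\ell(w)-\ell(z_w)\bigr)-N .
\end{align*}

\begin{thm}\label{mult thm}
For $L=L(\xi,\zeta,w)$ and every dominant $\la\in\Lambda$,
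\begin{equation*}
K_{\la,L}(q)=q^{E_\la}Q_\la(q^{-1}).
\end{equation*}
\end{thm}

\begin{rem}
By the inversion formula for Kazhdan--Lusztig polynomials, the sum over $y$ extracts the coefficient of a Kazhdan--Lusztig basis element of a finite parabolic subgroup of $\Wh$. So $Q_\la$ is a hybrid basis coefficient of the kind introduced in \cite{GH}.
\end{rem}

\subsection{Twisted involutions}

We recall the main results of \cite{Lu2}. Consider a Coxeter group with an automorphism $*$ of order at most two that preserves the simple reflections. An element $z$ is a \textit{twisted involution} if $z^*=z^{-1}$. Put $s\bullet z=sz$ if $sz=zs^*$, and $s\bullet z=szs^*$ otherwise. The free $\Z[u^{\pm1}]$-module with a basis $a_z$ indexed by the twisted involutions is a module for the Hecke algebra with parameter $u^2$, by the rule
\begin{equation}\label{LV action}
(T_s+1)a_z=c_s(z)(a_z+a_{s\bullet z}).
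\end{equation}
Here $c_s(z)$ is $1$, $u^2$, $1+u$ or $u^2-u$, according as $\ell(s\bullet z)-\ell(z)$ is $2$, $-2$, $1$ or $-1$. Over $\mathbb Q(u)$ the module is generated by $a_1$. It has a unique bar involution that fixes $a_1$ and is compatible with that of the Hecke algebra, namely
\begin{equation}\label{LV bar}
\overline{a_z}=(-1)^{\ell(z)}\,T_{z^{-1}}^{-1}\,a_{z^{-1}} .
\end{equation}
There is a unique element $A_z=\sum_{y\le z}P^\sigma_{y,z}(u)a_y$ with $\overline{A_z}=u^{-\ell(z)}A_z$, $P^\sigma_{z,z}=1$, and $\deg P^\sigma_{y,z}<(\ell(z)-\ell(y))/2$ for $y<z$. If $sz<z$, then $T_sA_z=u^2A_z$.

Let $\bM$ be this module for $(\Wh,*)$. Precisely, $z\in\Wh$ is a twisted involution when the affine map $z\delta$ is an involution. So $\bM$ is a direct sum of modules as above for the affine Coxeter group, one for each involution $\omega\delta$ with $\ell(\omega)=0$. Elements of length zero act by twisted conjugation. Every $n_\la$ is a twisted involution, and the theorem of Lusztig and Yun \cite{LY} reads
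\begin{equation}\label{LY}
P^\sigma_{n_\mu,n_\la}(-u)=P_{n_\mu,n_\la}(u).
\end{equation}
For weights outside the root lattice this is the generalization in \cite[\S6]{LY}.

\subsection{Signatures and unitarity}

Now let $\xi=\zeta$, $w^2=1$ and $x'=x$. Then $w_\circ^2=1$, and the involutions in the block correspond to the twisted involutions of $W_\xi$ for $g^*=w_\circ gw_\circ$. This defines $P^\sigma_{y,w}$ and $s\bullet y$ for them. Let $k(y)$ be the dimension of the $(-1)$-eigenspace of $y$, and put
\begin{equation*}
\sgn(y)=(-1)^{(\ell_\xi(y)+k(y)-k(w_\circ))/2}.
\end{equation*}
Then $\sgn(s\bullet y)=-\sgn(y)$. Summing over the involutions in the block, define
\begin{equation*}
Q^\sigma_\la(u)=\sum_y\sgn(w)\sgn(y)\,P^\sigma_{y,w}(u)\;[a_{z_y}]\bigl(\Theta_x^\top A_{n_\la}\bigr),
\end{equation*}
where $\Theta_x$ is now taken in $\HH(u^2)$.

\begin{thm}\label{sig thm}
For $L=L(\xi,\xi,w)$ with $w^2=1$ and every dominant $\la\in\Lambda$,
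\begin{equation*}
K^\theta_{\la,L}(q)=\pm\,q^{E_\la}Q^\sigma_\la(-q^{-1}),
\end{equation*}
with a sign independent of $\la$.
\end{thm}

\begin{cor}\label{unitary cor}
Let $L=L(\xi,\xi,w)\ne0$ with $w^2=1$. The $K$-type $V_\la$ has multiplicity $Q_\la(1)$ in $L$. For a suitable choice of the invariant Hermitian form, the signature on its multiplicity space is $Q^\sigma_\la(-1)$. The following are equivalent, where the signs must not depend on $\la$.
\begin{enumerate}
\item $L$ is unitary.
\item $Q^\sigma_\la(-u)=\pm Q_\la(u)$ for all dominant $\la$.
\item $Q^\sigma_\la(-1)=\pm Q_\la(1)$ for the finitely many dominant $\la\le2\xi$.
\end{enumerate}
\end{cor}

\begin{ex}
Let $\xi=\zeta=t\rho$ and $w=w_0$, and let $s_0$ be the affine simple reflection. In each case below $W_\xi$ is trivial and $z_w=1$.
\begin{enumerate}
\item Let $G=SL(2)$ and $\la=k\alpha$. For $0<t<1$ we have $x=1$ and $Q_\la=Q_\la^\sigma=1$. This is the complementary series. For $1<t<2$ we have $x=s_0$, and both polynomials equal $u$ for $k=0$ and $u^2$ for $k>0$. The signs disagree, so $L$ is not unitary.
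\item Let $G=SL(3)$ and $\frac12<t<1$, so that $x=s_0$. Let $V_\la$ be the adjoint module, for which $P_{1,n_\la}=1+u$ and $P^\sigma_{1,n_\la}=1-u$. Then
\begin{equation*}
Q_\la=u(1+u)+(u^2-u)=2u^2,\qquad Q^\sigma_\la=u(1-u)+(u^2-u)=0 .
\end{equation*}
Thus $K_{\la,L}=2q$, and the form is indefinite on this multiplicity space.
\end{enumerate}
\end{ex}

\section{Crossing walls}\label{proof sec}

We prove Theorem \ref{sig thm} by deforming $\xi$ as in \cite{ALTV} and checking that both sides change in the same way. Theorem \ref{mult thm} then follows from a simpler version of the same argument. Throughout, $\la$ is fixed, $u=-q^{-1}$, and $q^{1/2}$ is adjoined to the scalars.

\subsection{A function on alcoves}

For $x\in\Wh$ put $m(x)=\Theta_x^\top A_{n_\la}\in\bM$. Then
\begin{equation}\label{up}
m(xs)=T_s\,m(x)\qquad\text{if the step from $x\mathcal A$ to $xs\mathcal A$ is upward.}
\end{equation}
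Let $\iota(\kappa)=\mu-w\kappa$ be an involution, with $\mu\in\Lambda$ and $w\in W$. For generic $\kappa$, choose $x$ at $\kappa$, put $z=x^{-1}\iota x\delta$, and define
\begin{equation*}
d(\kappa,\iota)=q^{\,e(x)-N+(\ell(n_\la)+\ell(w)-\ell(z))/2}\;[a_z]\,m(x).
\end{equation*}
This depends only on $\iota$ and the alcove of $\kappa$. The length $\ell(z)$ is the number of walls separating $\kappa$ from $\iota\kappa$. The idea of shortening $z$ by moving $\kappa$ toward the fixed space of $\iota$ is borrowed from He and Nie \cite{HN}.

\begin{lem}\label{alcove lem}
\begin{enumerate}
\item Let $\kappa$ and $\kappa'$ be generic. Suppose that the segment from $\kappa$ to $\kappa'$ crosses walls only upward, and that the broken line through $\kappa,\kappa',\iota\kappa',\iota\kappa$ crosses no wall twice. Then $d(\kappa,\iota)=d(\kappa',\iota)$.
\item Let $\alpha$ be a simple root with $0<\inner{\cdot}{\alpha^\vee}<1$ on $x\mathcal A$. Then $m(x)=u^2m(s_\alpha x)$ and $e(x)=e(s_\alpha x)+1$.
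\end{enumerate}
\end{lem}

\begin{proof}
(1) If $l$ walls separate $\kappa$ from $\kappa'$, the second hypothesis says that $\ell(z)$ drops by $2l$. So each step of a minimal gallery replaces $z$ by an element $szs^*$ of length $\ell(z)-2$. By \eqref{up} and \eqref{LV action},
\begin{equation*}
[a_{szs^*}]\,m(xs)=u^2\,[a_z]\,m(x).
\end{equation*}
The exponent of $q$ in $d$ rises by $2$, so $d$ is unchanged.

(2) For $x=1$ this holds because $T_{s_\alpha}A_{n_\la}=u^2A_{n_\la}$. In general, join $\mathcal A$ to $x\mathcal A$ by a gallery inside the strip. Its reflection in $s_\alpha$ has the same type, and the same upward steps, since $s_\alpha$ permutes $\Phi^+\setminus\{\alpha\}$.
\end{proof}

\subsection{The twisted Grothendieck group of a block}

Fix a dominant $\xi=\zeta$ and a block containing an involution. A complex group has no real roots, so the composition factors of $\Delta_w$ and $\nabla_w$ are Tate twists of modules $\LL_y$ with $y$ in the block \cite[Theorem 1.1]{DV1}. Take the Grothendieck group of $\theta$-equivariant Hodge modules with such composition factors. Let $\KK$ be its quotient in which changing the sign of $\theta$ negates a class and the objects $\MM\oplus\theta^*\MM$ are zero. Let $u$ act by tensoring with $H^2_c(\mathbb A^1)$.

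Then $\KK$ is free on the classes $[\Delta_w]$, where $w$ runs over the involutions in the block. The action of $u$ lowers Hodge degrees by one. So by (H1), $K^\theta_\la$ is a $q$-linear function on $\KK$.

We must choose the sign of each $[\Delta_w]$, in a way that can be compared between different $\xi$. The involution $(-1)^p\theta$ of $\gr\Gamma(\MM)$ is $\C[\fg]$-linear. Let $r(\MM)$ be the multiplicity of the regular nilpotent orbit in its $+1$-eigenmodule, minus the multiplicity in its $-1$-eigenmodule. This is an additive function on $\KK$, linear for the specialization $q^{1/2}=1$.

The regular orbit has multiplicity one in the associated cycle of a principal series. We may therefore normalize $\theta$ by
\begin{equation}\label{normalize}
r(\Delta_w)=r(\nabla_w)=1 .
\end{equation}
The isomorphisms in (H2) respect this normalization. The module $\LL_{w_\circ}=\Delta_{w_\circ}$ is a composition factor of every $\Delta_w$ in the block, and it accounts for the whole multiplicity. Hence
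\begin{equation}\label{r zero}
r(\LL_w)=0\qquad\text{for }w\ne w_\circ .
\end{equation}
Put $\beta_w=q^{-(\ell(w)+\ell_\xi(w))/2}[\Delta_w]$. For integral $\xi$, the next lemma is essentially the geometric construction of \cite{LV}.

\begin{lem}\label{block lem}
Identify $\KK$ with the module of twisted involutions of $W_\xi$ by $a_w=\sgn(w)\beta_w$. Then
\begin{equation*}
\overline{\beta_w}=q^{(\ell_\xi(w)-\ell(w))/2}[\nabla_w],\qquad
A_w=\pm\,q^{-(\ell(w)+\ell_\xi(w))/2}[\LL_w].
\end{equation*}
\end{lem}

\begin{proof}
Let $\mathbb D$ be Hermitian duality, multiplied by the signed power of $q$ that makes it fix $\beta_{w_\circ}$. For each simple reflection $s$ of $W_\xi$ we construct an operator $C_s$ on $\KK$ such that
\begin{equation}\label{Cs}
C_s\beta_w=c_s(w)(\beta_w-\beta_{s\bullet w}),\qquad \mathbb D\,C_s=u^{-2}C_s\,\mathbb D .
\end{equation}

Suppose first that $s$ is simple in $W$. Let $\pi:\BB\times\BB\to G/P_s\times G/P_s$ be the corresponding $\PP^1\times\PP^1$-bundle. After tensoring with the same line bundle on both factors, the twist descends along $\pi$. Put $C_s=\pi^*\pi_!$. The second relation holds because $\pi$ is smooth and proper of relative dimension two.

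The local system on $O_w$ descends to $\pi(O_w)$. The preimage of $\pi(O_w)$ consists of $O_w$, $O_{s\bullet w}$, and possibly two more orbits, which $\theta$ exchanges. The orbit $O_w$ meets a fiber in a point, an affine plane, a diagonal, or the complement of a diagonal, in the four cases of \eqref{LV action}. The traces of $\theta$ on the compactly supported cohomology of the first three are $1$, $u^2$ and $1+u$. The trace for the whole fiber is $1+u^2$, so for the fourth it is $u^2-u$.

Thus $C_s$ acts by the right side of \eqref{LV action} on the $!$-extensions of the pulled back local system, taken without Tate twists. The Hodge filtration of such an extension from $O_y$ begins in degree $\operatorname{codim}O_y=N-\ell(y)$. Also $\ell-\ell_\xi$ has the same value at $w$ and $s\bullet w$. Therefore
\begin{equation}\label{Cs sign}
C_s\beta_w=c_s(w)(\beta_w\pm\beta_{s\bullet w}).
\end{equation}
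The image of $C_s$ involves only simple modules that are pulled back along $\pi$, so it does not involve $\LL_{w_\circ}$.

Now suppose that the root $\gamma$ of $s$ is not simple in $\Phi^+$. Choose a simple root $\alpha$ with $\inner{\gamma}{\alpha^\vee}>0$. Then $\alpha\notin\Phi^+_\xi$, and $s_\alpha\gamma$ is a simple root of $\Phi^+_{s_\alpha\xi}$ of smaller height. The intertwining functor for a nonintegral simple root is an exact equivalence commuting with duality up to a twist. Applied in the first factor, it takes the $!$-extension from $O_y$ to that from $O_{s_\alpha y}$, tensored with $H_c^2(\mathbb A^1)$ when $s_\alpha y<y$; see \cite{DV1}.

Apply this functor in both factors. The result commutes with $\theta$ and preserves integral length. Up to signs and one common power of $q$, it sends $\beta_w$ to the class $\beta_{s_\alpha ws_\alpha}$ for the twist $s_\alpha\xi$. The derivation of \eqref{Cs sign} did not use dominance. So by induction on height we obtain $C_s$ satisfying \eqref{Cs sign} and the duality relation, whose image does not involve $\LL_{w_\circ}$. Now $r\circ C_s=0$ by \eqref{r zero}. In each pair $\{w,s\bullet w\}$ the two equations \eqref{Cs sign} have the same sign, and at least one of the two constants is nonzero at $u=-1$. So \eqref{normalize} forces the minus sign, which proves \eqref{Cs}.

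By \eqref{Cs}, $C_s=T_s+1$ under our identification, and $\mathbb D$ is the bar involution. So $\overline{\beta_w}$ is a signed power of $q$ times $[\nabla_w]$. The power is determined by $[a_w]\overline{a_w}=u^{-\ell_\xi(w)}$. For $w=gw_\circ$, formula \eqref{LV bar} reads
\begin{equation}\label{beta bar}
\overline{\beta_w}=(-1)^{\ell_\xi(w)}\,T_{g^{-1}}^{-1}\,\beta_{g^{-1}wg}.
\end{equation}
Since $r\circ T_s=-r$, we get $r(\overline{\beta_w})=1$, and this determines the sign.

Finally, $\LL_w$ is self-dual up to a twist, and the other composition factors of $\Delta_w$ have smaller weight. These are the two properties that characterize $A_w$.
\end{proof}

\subsection{Proof of Theorem \ref{sig thm}}

By the second formula of Lemma \ref{block lem}, and because $\ell(z_y)+\ell_\xi(y)$ is constant on a block (see below), the theorem follows from the next statement.

\begin{prop}\label{standard prop}
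For every dominant parameter $(\xi,\xi,w)$ with $w^2=1$,
\begin{equation*}
K^\theta_{\la,\Delta_w}(q)=d(\xi-\ep\rho,\iota_w).
\end{equation*}
\end{prop}

Two more lemmas are needed. The first shows that the expected formula for $\Delta_w$ forces a formula of the same kind for $\nabla_w$.

\begin{lem}\label{nabla lem}
Let $D$ be the linear function on $\KK$ with $D[\Delta_y]=d(\xi-\ep\rho,\iota_y)$ for all $y$. Then $D[\nabla_w]=d(\xi-\ep w\rho,\iota_w)$.
\end{lem}

\begin{proof}
Let $x$ lie at $\xi-\ep\rho$. For $g\in W_\xi$, let $\hat g$ be the affine map with linear part $g$ that fixes $\xi$, and put $\dot g=x^{-1}\hat gx$. The walls of $x\mathcal A$ through $\xi$ correspond to the simple roots of $\Phi^+_\xi$. So $g\mapsto\dot g$ is an isomorphism of Coxeter groups onto a standard parabolic subgroup of $\Wh$.

The map $\iota_y$ fixes $\xi$ and has linear part $-y$. Hence the walls between $\xi-\ep\rho$ and its image $\xi+\ep y\rho$ are those through $\xi$ whose roots $\alpha$ satisfy $y^{-1}\alpha>0$. Thus
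\begin{equation*}
\ell(z_y)=|\Phi_\xi^+|-\ell_\xi(y),\qquad z_{s\bullet y}=\dot s\bullet z_y .
\end{equation*}
Define a linear map $\Psi$ from $\KK$ to the dual of $\bM$ by $\Psi(\beta_y)=[a_{z_y}]$. Then $D(b)=q^{c}\,\Psi(b)(m(x))$ for a constant $c$.

From \eqref{LV action} and $c_s(z)+c_s(s\bullet z)=1+u^2$ we obtain
\begin{equation}\label{dual action}
[a_z]\circ(u^2-T_s)=c_s(s\bullet z)\bigl([a_z]-[a_{s\bullet z}]\bigr).
\end{equation}
The map $y\mapsto z_y$ reverses lengths, so comparison with \eqref{Cs} gives $\Psi((T_s+1)b)=\Psi(b)\circ(u^2-T_{\dot s})$. Equivalently,
\begin{equation*}
\Psi(T_s^{-1}b)=-u^{-2}\,\Psi(b)\circ T_{\dot s}.
\end{equation*}
Write $w=gw_\circ$ and $l=\ell_\xi(w)$. By \eqref{beta bar},
\begin{equation*}
\Psi(\overline{\beta_w})(m(x))=u^{-2l}\,[a_{z'}]\,T_{\dot g^{-1}}m(x),\qquad z'=z_{g^{-1}wg}=(x\dot g)^{-1}\iota_w(x\dot g)\delta .
\end{equation*}
The alcove $x\mathcal A$ is below every wall through $\xi$. So $T_{\dot g^{-1}}m(x)=m(x\dot g)$ by \eqref{up}, and $e(x\dot g)=e(x)+l$. Also $\ell(z')=\ell(z_w)$. Lemma \ref{block lem} now gives
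\begin{equation*}
D[\nabla_w]=q^{\,c+(\ell(w)+l)/2+l}\;[a_{z'}]\,m(x\dot g),
\end{equation*}
and this is the value of $d(\cdot,\iota_w)$ on $x\dot g\mathcal A$. That alcove contains $\xi-\ep w\rho$, because $w_\circ\rho$ is positive on the coroots of $\Phi_\xi^+$.
\end{proof}

\begin{lem}\label{move lem}
Let $\varphi=\rho-w\rho$ and $0<\ep'\ll\ep$. Then
\begin{align*}
d(\xi-\ep\rho,\iota_w)&=d(\xi-\ep\varphi-\ep'\rho,\iota_w),\\
d(\xi-\ep w\rho,\iota_w)&=d(\xi+\ep\varphi-\ep'\rho,\iota_w).
\end{align*}
\end{lem}

\begin{proof}
Put $\psi=\rho+w\rho$ and $\kappa_t=\xi+\ep(\mp\varphi-t\psi)$, so that $\iota_w\kappa_t=\kappa_{-t}$. The point $\kappa_1$ is $\xi-2\ep\rho$ or $\xi-2\ep w\rho$. Let $t$ decrease from $1$ to a small positive number.

If the wall through $\xi$ with root $\alpha>0$ is crossed, then $|\inner{\varphi}{\alpha^\vee}|<|\inner{\psi}{\alpha^\vee}|$. This forces $\inner{w\rho}{\alpha^\vee}>0$, so $\inner{\psi}{\alpha^\vee}>0$ and the crossing is upward. Lemma \ref{alcove lem}(1) therefore applies. If $\inner{\varphi}{\alpha^\vee}=0$, then $\inner{\psi}{\alpha^\vee}=2\inner{\rho}{\alpha^\vee}$. So the last alcove contains $\xi\mp\ep\varphi-\ep'\rho$.
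\end{proof}

\begin{proof}[Proof of Proposition \ref{standard prop}]
We use induction on $\ell(w)$, for all dominant $\xi$ at once.

Let $w=1$ and $\mu=2\xi$. Every positive coroot is weakly increasing along the sequence $-\ep\rho$, $\xi-\ep\rho$, $\xi+\ep\rho$, $\mu+\ep\rho$. By Lemma \ref{alcove lem}(1), $d(\xi-\ep\rho,\iota_1)=d(-\ep\rho,\iota_1)$. To compute the latter take $x=w_0$. Then $e(x)=-N$, $m(x)=u^{-2N}A_{n_\la}$ and $z=n_\mu$. The value is
\begin{equation*}
q^{(\ell(n_\la)-\ell(n_\mu))/2}P^\sigma_{n_\mu,n_\la}(-q^{-1})=K_{\la,\mu}(q),
\end{equation*}
by \eqref{LY} and \eqref{LK}. This agrees with Example \ref{tempered ex} and \eqref{normalize}.

Let $w\ne1$. Then $\varphi=\rho-w\rho$ is a nonempty sum of positive roots, and $w\varphi=-\varphi$. The weights $\xi_t=\xi-t\varphi$ give parameters with the same $w$ and the same $\iota_w$. Let $t_0\ge0$ be the largest $t$ for which $\xi_t$ is dominant. For $0\le t\le t_0$, let $R(t)$ be the difference of the two sides of the proposition at $\xi_t$.

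By (H2) and Lemma \ref{move lem}, $R(t+\ep)=R(t)$ for $t<t_0$. By (H2) and Lemmas \ref{nabla lem} and \ref{move lem}, $R(t-\ep)$ is the value of $K^\theta_\la-D$ on $[\nabla_w]$ at $\xi_t$, for $t>0$. But $[\nabla_w]$ is $\pm[\Delta_w]$ plus a combination of classes $[\Delta_y]$ with $\ell(y)<\ell(w)$. By induction, $R(t-\ep)=\pm R(t)$. So the vanishing of $R$ is a locally constant condition on $[0,t_0]$, and we may assume that $t_0=0$.

Then some simple root $\alpha$ has $\inner{\xi}{\alpha^\vee}=0$ and $\inner{\varphi}{\alpha^\vee}>0$. The inequality says that $w\alpha<0$. So $s\bullet w$ is shorter than $w$, where $s=s_\alpha$. It remains to show that $K^\theta_\la$ and $D$ both vanish on $\beta_w-\beta_{s\bullet w}$.

By \eqref{Cs}, this class involves only modules pulled back along $\pi$ and tensored with a line bundle of degree $(-1,-1)$ on the fibers. These have no global sections, so $K^\theta_\la$ vanishes. On the other side $x\dot s=s_\alpha x$. So \eqref{up} and Lemma \ref{alcove lem}(2) give $T_{\dot s}m(x)=u^2m(x)$, and $D$ vanishes by \eqref{dual action}.
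\end{proof}

\subsection{Proof of Theorem \ref{mult thm}}\label{double sub}

We repeat the argument with $\theta$ forgotten and the combinatorics doubled. Replace $\Lambda_\R$, $\Wh$, $\rho$, $\xi$ and $N$ by $\Lambda_\R^2$, $\Wh^2$, $(\rho,\rho)$, $(\xi,\zeta)$ and $2N$. Replace $\delta$ and $w$ by the involutions
\begin{equation*}
(\kappa,\kappa')\mapsto(\delta\kappa',\delta\kappa),\qquad(\kappa,\kappa')\mapsto(w\kappa',w^{-1}\kappa),
\end{equation*}
the second of which has length $2\ell(w)$. The twisted involutions are now the pairs $(z,(z^*)^{-1})$, and only the first two cases of \eqref{LV action} occur. The module $\bM$ becomes the bimodule $\HH(u^2)$, the polynomials $P^\sigma(u)$ become $P(u^2)$, and $m(x,x')=\Theta_x^\top C_\la\Theta_{x'^*}$. Lemmas \ref{alcove lem} and \ref{move lem} hold with the same proofs.

On the geometric side, let $\KK$ be the ordinary Grothendieck group of the block. Let $u^2=q^{-2}$ act by tensoring with $H^2_c(\mathbb A^1)$, replace $K^\theta_\la(q)$ by $K_\la(q^2)$, and let $r$ be the multiplicity of the regular orbit. The operator $C_s$ now comes from a $\PP^1$-bundle in one factor. Its fibers meet the orbits in a point and a line, which gives the constants $1$ and $u^2$. So Lemma \ref{block lem} holds with $\sgn(y)=(-1)^{\ell_\xi(y)}$, and Lemma \ref{nabla lem} follows.

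The inductive step is unchanged. For $w=1$ and $\mu=\xi+\zeta$, the sequence used in the base case becomes
\begin{equation*}
(0,0)-\ep(\rho,\rho),\quad(\xi,\zeta)-\ep(\rho,\rho),\quad(\xi,\zeta)+\ep(\rho,\rho),\quad(\mu,\mu)+\ep(\rho,\rho).
\end{equation*}
It is still weakly increasing for every positive coroot, and \eqref{LK} gives the value $K_{\la,\mu}(q^2)$. We conclude that $K_{\la,L}(q^2)=q^{2E_\la}Q_\la(q^{-2})$. \qed

\subsection{Proof of Corollary \ref{unitary cor}}

The multiplicity and the signature come from the two theorems and (H3). The equality $K^\theta_{\la,L}(1)=\pm K_{\la,L}(1)$ says that $(-1)^p\theta$ is the scalar $\pm1$ on the whole multiplicity space. It is therefore equivalent to $K^\theta_{\la,L}=\pm K_{\la,L}$. This gives $(1)\Leftrightarrow(2)$, and $(2)\Rightarrow(3)$ is clear.

In both inductions, $\xi$ and $\zeta$ only move down in the order $\le$, through finitely many walls. Hence
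\begin{equation*}
K^\theta_{\la,L}\mp K_{\la,L}=\sum_{\mu\le2\xi}f_\mu(q)\,K_{\la,\mu}(q),
\end{equation*}
where $\mu$ is dominant and $f_\mu$ is independent of $\la$. If $\mu$ is minimal with $f_\mu\ne0$, the right side is nonzero at $\la=\mu$. So (3) forces every $f_\mu$ to vanish, and (2) follows. \qed

\section{An application to ribbon tableaux}

We now take $G=GL(n)$, so that $\Lambda=\Z^n$, and evaluate Theorem \ref{mult thm} for representations induced from finite dimensional ones.

\subsection{LLT polynomials}

Let $\eta=(\eta_1,\dots,\eta_t)$ be a composition of $n$. Let $\nu$ be a tuple of skew shapes $\beta^{(i)}/\gamma^{(i)}$, where $\beta^{(i)}\supseteq\gamma^{(i)}$ are weakly decreasing vectors in $\Z^{\eta_i}$. Fix real numbers $0<o_1<\dots<o_t<1$. The cell $\mathsf x$ in row $j$ and column $k$ of the $i$-th shape has \textit{content} $c(\mathsf x)=k-j+o_i$. A pair of cells $(\mathsf x,\mathsf y)$ is \textit{attacking} if $0<c(\mathsf y)-c(\mathsf x)<1$. In the form used in \cite{HHL}, the LLT polynomial is
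\begin{equation*}
G_\nu(X;q)=\sum_Sq^{\inv(S)}X^S .
\end{equation*}
Here $S$ runs over tuples of column strict tableaux of shape $\nu$, and $\inv(S)$ counts attacking pairs with $S(\mathsf x)>S(\mathsf y)$. Let $m_\nu$ be the largest value of $\inv$.

Let $\xi$ be the decreasing rearrangement of the $n$ numbers $\beta^{(i)}_j-j+o_i$. Let $\chi$ be that of the numbers $\gamma^{(i)}_j-j+o_i$, and put $\zeta=\delta\chi$. There is a single block, with $W_\xi\cong S_{\eta_1}\times\dots\times S_{\eta_t}$. Let $w$ be its longest element and put $L_\nu=L(\xi,\zeta,w)$.

All $P_{y,w}$ equal $1$. By Weyl's character formula, $L_\nu$ is therefore parabolically induced from a finite dimensional representation of $\prod_iGL(\eta_i,\C)$. So $\gr L_\nu$ is supported in the closure of the Richardson orbit of this Levi subgroup. This closure is the variety $X_\mu$ of \cite{SW}, where $\mu$ is the decreasing rearrangement of $\eta$.

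\begin{thm}\label{llt thm}
Summing over partitions $\la$ with at most $n$ parts,
\begin{equation*}
\sum_\la K_{\la,L_\nu}(q)\,s_\la(X)=q^{m_\nu}G_\nu(X;q^{-1}).
\end{equation*}
\end{thm}

\begin{cor}
For every partition $\mu$ of $n$ and every $j$ there is a finitely generated graded $GL(n)$-equivariant module, supported in the closure of the nilpotent class of Jordan type $\mu$, with the following properties. It is a direct sum of shifts of modules $\gr L_\nu$. For each partition $\la$ of $n$, the graded multiplicity of $V_\la$ in it is the coefficient of $t^j$ in the Macdonald--Kostka polynomial $\widetilde K_{\la,\mu}(q^{-1},t)$.
\end{cor}

\begin{proof}
By \cite{HHL}, the coefficient of $t^j$ in $\widetilde H_\mu(X;q,t)$ is a sum of powers of $q$ times polynomials $G_\nu$, where $\nu$ is a tuple of ribbons whose sizes are the columns of $\mu$. Add empty rows so that $\eta=\mu^t$, and apply Theorem \ref{llt thm}.
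\end{proof}

\subsection{Proof of Theorem \ref{llt thm}}

Once Theorem \ref{mult thm} has brought us into the Hecke algebra, the calculation is a form of the Fock space argument of Leclerc and Thibon \cite{LT}; see also \cite{BHMPS} and \cite{GH}. Put $v=q^{1/2}$ and work in $\HH(q^{-1})$.

The group $\Wh$ acts freely on the orbit of the generic point $\chi+\ep\rho$. Fix a point $\kappa_0\in\mathcal A$ of this orbit, and put $M(x\kappa_0)=v^{e(x)}C_0\Theta_x$. The $M(\kappa)$ with $\kappa$ dominant form a basis of $C_0\HH(q^{-1})$. Let $Y_1,\dots,Y_n$ be the Bernstein elements, so that $Y^\mu=v^{e(t_\mu)}\Theta_{t_\mu}$. Symmetric polynomials in $Y$ are central, and
\begin{equation*}
v^{\ell(n_\la)-N}C_\la=C_0\,s_\la(Y)
\end{equation*}
by \cite{Lu1}.

For $y$ in the block, (H2) identifies $\gr\nabla_y$ with the graded module of the generic parameter $(\xi-\ep y\rho,\zeta+\ep\rho,y)$. Apply Theorem \ref{mult thm} to this parameter, choosing $x$ so that $z_y=1$. Since $[T_1]T_{x^{-1}}h=q^{-\ell(x)}[T_x]h$, the result is
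\begin{equation*}
K_{\la,\nabla_y}=v^{\ell(y)-N}\,[M(\xi-\ep y\rho)]\;s_\la(Y)M(\chi+\ep\rho).
\end{equation*}
Lemma \ref{block lem}, in the form of subsection \ref{double sub}, expresses $\LL_w$ through the $\nabla_y$. Since $P_{y,w}=1$, we get
\begin{equation}\label{alternating}
K_{\la,L_\nu}=v^{\ell(w)-N}\sum_y(-v)^{\ell_\xi(y)-\ell_\xi(w)}\,[M(\xi-\ep y\rho)]\;s_\la(Y)M(\chi+\ep\rho).
\end{equation}

Regard a dominant $\kappa$ as a set of $n$ particles on the real line. Since $\Theta_{t_\mu x}=\Theta_{t_\mu}\Theta_x$, the elementary symmetric polynomial $e_k(Y)$ sends $M(\kappa)$ to the sum of the $M(\kappa')$, where $\kappa'$ is obtained by adding $1$ to $k$ of the coordinates. Two coordinates of $\kappa'$ that are out of order differ by less than $1$. As in Lemma \ref{alcove lem}(2), each adjacent transposition used to sort them contributes a factor $v$. So $e_k(Y)$ moves $k$ particles up by one unit in all possible ways, with a factor $v$ whenever one particle overtakes another.

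Each particle has a \textit{site} in some $\Z+o_i$, a \textit{color} $i$, and a small displacement from its site, inherited from $\ep\rho$. Let $j(\kappa)$ count the pairs of one color in which the higher particle has the smaller displacement. Define a linear map $\Pi$ to the free module on sets of sites. It sends $M(\kappa)$ to $0$ if two particles share a site, and otherwise to $(-v)^{-j(\kappa)}$ times the set of occupied sites. We have $j(\xi-\ep y\rho)=\ell_\xi(w)-\ell_\xi(y)$. So the sum in \eqref{alternating} is the coefficient of $\xi$ in $\Pi(s_\la(Y)M(\chi+\ep\rho))$.

Suppose two particles of $\kappa$ share a site. In any term of $e_k(Y)M(\kappa)$ that survives $\Pi$, exactly one of them moves. Moving the lower one instead of the upper one adds one overtaking and increases $j$ by one, so these two terms cancel. If no site is shared before or after a move, then $j$ does not change. Hence only sequences of moves in which no site is ever shared contribute, and for these $j=0$.

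By the dual Cauchy identity, $\sum_\la K_{\la,L_\nu}s_{\la^t}(X)$ is computed by applying $\sum_kX_i^ke_k(Y)$ at the times $i=1,2,\dots$. A cell $\mathsf y$ of $\nu$ stands for the move of its row's particle from $c(\mathsf y)-1$ to $c(\mathsf y)$. Record the time of this move in the cell. The contributing sequences become the fillings $S$ of $\nu$ that increase strictly along rows and weakly down columns.

Consider a cell $\mathsf y$, and a particle of another color whose path contains a site between $c(\mathsf y)-1$ and $c(\mathsf y)$. Let $\mathsf x$ and $\mathsf x'$ be the moves by which that particle enters and leaves the site, with times $-\infty$ and $+\infty$ if there are no such moves. The move $\mathsf y$ overtakes it exactly when $S(\mathsf x)<S(\mathsf y)<S(\mathsf x')$. Otherwise exactly one of $S(\mathsf x)\ge S(\mathsf y)$ and $S(\mathsf y)\ge S(\mathsf x')$ holds.

Every attacking pair occurs once as a pair $(\mathsf x,\mathsf y)$ and once as a pair $(\mathsf y,\mathsf x')$. So the number of overtakings is a constant minus $2\inv'(S)$, where $\inv'$ counts attacking pairs whose first entry is at least the second. By superization \cite[\S4]{HHL}, $\sum_Sq^{\inv'(S)}X^S$ is the image of $G_\nu(X;q)$ under $s_\la\mapsto s_{\la^t}$. This proves the theorem up to a power of $q$.

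The lowest $K$-type of $L_\nu$ is the partition formed by the row lengths of $\nu$, and it occurs in degree $0$ \cite[Theorem 1.3]{DV1}. So the left side of the theorem is a polynomial in $q$ with nonzero constant term, and the power is $q^{m_\nu}$. \qed

\end{document}
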